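\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{hypothesis}{Hypothesis}
\numberwithin{equation}{section}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cut}{\mathfrak{c}}
\newcommand{\jb}[1]{\langle #1\rangle}

\title[Kinetic limit of a three-wave system]{Kinetic limit and failure of the wave kinetic equation for a deterministic three-wave system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the KP-I equation with a weak nonlinearity truncated in frequency, on a two-dimensional torus much larger than the mean free path. There is no noise, and the initial data are Gaussian with a smooth spectrum that may be far from equilibrium. We prove that the spectrum has a limit on an interval of the kinetic time scale, and that this limit is analytic in time. We then show that in general the limit does not solve the wave kinetic equation. The two agree to first order in the kinetic time, but an interference term, which we compute explicitly, separates them at second order. The kinetic time is reached through a rough path estimate in a space of Lipschitz functions of the Gaussian data.
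\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The object of this paper is the three-wave system
\begin{equation}\label{KP}
\frac{\dd}{\dd t}U_k=i\omega_kU_k+\frac{i\varepsilon}{N}\,k_x\sum_{j+p=k}\psi(k)\psi(j)\psi(p)\,U_jU_p,
\qquad \omega_k=k_x^3+\eta\frac{k_y^2}{k_x},
\end{equation}
where $k=(k_x,k_y)$ runs over a bounded part of $\Z^2/N$ and $\eta>0$. This is the KP-I equation on a torus of size $N$, with a smooth frequency cut-off $\psi$ in the nonlinearity. The initial modes are Gaussian, with $\E|U_k(0)|^2=n_0(k)$. We work in the regime for which wave turbulence theory was designed:
\begin{itemize}
\item The nonlinearity is weak, $\varepsilon\to0$, and the time is $t=\tau/\varepsilon^2$ with $\tau$ of order one.
\item The box is large, $N\gg\varepsilon^{-2}$, so that no wave packet travels around the torus.
\end{itemize}
The theory predicts that $\E|U_k(\tau/\varepsilon^2)|^2$ converges to the solution $n^{\rm kin}(\tau,k)$ of a wave kinetic equation $\partial_\tau n=\mathcal C(n)$, recalled in \eqref{WK}. The kinetic equation of KP-I is a classical example of the theory, see \cite{ZS,Zak,Naz} and the recent study \cite{KKNN}.

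Faou \cite{Faou} considered \eqref{KP} with a random forcing of the phases. He derived the linearized kinetic equation near equilibrium, in a limit where the noise is removed last. He also showed that without noise, and for almost every $\eta$, the spectrum is frozen when $\varepsilon\to0$ before $N\to\infty$. That is an effect of the discreteness of the frequencies. It leaves open the main question, namely whether the deterministic system in a large box follows the nonlinear kinetic equation.

We show that it does not. More precisely, we prove that for $\tau\in[0,\tau_0]$,
\begin{equation}\label{result}
\E|U_k(\tau/\varepsilon^2)|^2\longrightarrow n(\tau,k)\quad\text{weakly},\qquad
n(\tau)=n^{\rm kin}(\tau)-\tau^2\mathcal R(n_0)+\mathcal O(\tau^3),
\end{equation}
where $\mathcal R$ is a cubic map, which is not zero when the support of $\psi$ is large enough. Some comments are in order.
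\begin{itemize}
\item The time $\tau_0$ and the discrepancy are independent of $\varepsilon$ and $N$. The result holds for every $\eta>0$ and involves no arithmetic condition. The resonant manifold is smooth and the collision operator is bounded.
\item The failure is generic. On every line in a fixed direction in the space of initial spectra, it occurs for all but at most three admissible points. In particular it occurs arbitrarily close to the Rayleigh--Jeans equilibrium.
\item The cause is the degeneracy of the dispersion law found by Zakharov and Schulman \cite{ZS}. Wave vectors can be labelled by pairs of real numbers so that the resonances read $k_{ab}=k_{ac}+k_{cb}$. Three waves $k_{ac},k_{cd},k_{db}$ then produce $k_{ab}$ along two resonant routes, through $k_{ad}$ or through $k_{cb}$. The kinetic equation adds the intensities of the two routes, whereas their amplitudes interfere. Heuristically, a packet $k_{ab}$ moves along the intersection of two planes in space-time, labelled $a$ and $b$. Four planes always bound a tetrahedron, so recollisions are not rare.
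\item The result concerns a short kinetic time and a truncated nonlinearity. We do not treat the linearized equation, nor other dispersion laws.
\end{itemize}

For cubic Schr\"odinger equations, the kinetic time was reached by Lukkarinen and Spohn \cite{LS} at equilibrium, and by Deng and Hani \cite{DH1,DH2} out of equilibrium in dimension at least three. In those cases kinetic theory is correct. For quadratic nonlinearities, de Suzzoni and Tzvetkov \cite{dST} treated the KP equations on much shorter times, and Ampatzoglou, Collot and Germain \cite{ACG} came within an arbitrarily small power of the kinetic time for dispersion laws close to the Laplacian. A quadratic Klein--Gordon system in dimension at least three, driven by resonances of higher order, is treated in \cite{dSST}. Staffilani and Tran \cite{ST} derived a three-wave kinetic equation for a lattice Zakharov--Kuznetsov equation with phase noise. They argue that noise is needed there because the dispersion law is constant on a hyperplane, an obstruction due to Lukkarinen \cite{Luk} and different from ours. To our knowledge, neither the existence of the limit in \eqref{result} nor its disagreement with the kinetic equation was known.

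The main task is to bound the terms $u_m$ of the Duhamel series geometrically in $m$, uniformly in $\varepsilon$. One cannot do this by discarding crossing diagrams, since some of them survive. Instead we measure $u_m$ by the operator norm of its differential with respect to the data. The Maurey--Pisier inequality \cite{Pis} then reduces every product estimate to the norm of a random matrix that is linear or bilinear in independent Gaussian vectors. Two iterated integrals suffice, by Davie's argument for rough differential equations \cite{Davie}.

Several of these ideas have precedents. Iterated integrals of a dispersive nonlinearity were used as a rough path by Gubinelli \cite{Gub}. Random matrix inequalities replace diagrams in the work of Black, Drogin and Hern\'andez on linear random Schr\"odinger equations, see \cite{Her}. Bounds on a random tensor by its matrix rearrangements are due to Deng, Nahmod and Yue \cite{DNY}. Such bounds lose a factor that grows with the dimension, which we cannot afford. We remove it using the geometry of the resonances, in the spirit of \cite{BBvH}.

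\section{A deterministic model}

\subsection{Frequencies and random initial data}
Let $\D=-\D$ be a bounded open subset of $\R^2$ whose closure does not meet $\{k_x=0\}$, and let $\D_N=\D\cap\Z^2/N$. Let $\mathcal G$ be the Gevrey class of real compactly supported functions $f$ such that $\|\nabla^mf\|_\infty\le C_f^{m+1}(m!)^2$ for all $m$. It contains cut-off functions and is dense in $C_c(\R^2)$.

\begin{hypothesis}\label{hyp}
The functions $\psi,n_0\in\mathcal G$ are even, non-negative and supported in $\D$. The initial data are $U_k(0)=\sqrt{n_0(k)}\,g_k$ for $k\in\D_N$. Here $g_{-k}=\overline{g_k}$, and the $g_k$ with $k_x>0$ are independent standard complex Gaussian variables.
\end{hypothesis}

The flow preserves the relation $U_{-k}=\overline{U_k}$ and the sum $\sum|U_k|^2$, so it is global. The Rayleigh--Jeans equilibria of \cite{Faou} correspond to $n_0$ constant on the support of $\psi$. For a fixed $\beta\in(0,\frac14)$, as small as we wish, we assume
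\begin{equation}\label{regime}
\varepsilon^{-2-\beta}\le N\le\varepsilon^{-1/\beta}.
\end{equation}

\subsection{Interaction representation}
Set $T=\varepsilon^{-2}$ and
\[
\Omega(j,p)=\omega_{j+p}-\omega_j-\omega_p,\qquad \chi(j,p)=(j_x+p_x)\,\psi(j+p)\psi(j)\psi(p).
\]
On a lattice whose cells have area $\nu$, define
\begin{equation}\label{B}
B_s(u,v)_k=i\sqrt{\nu T}\sum_{j+p=k}\chi(j,p)\,e^{-iTs\Omega(j,p)}u_jv_p .
\end{equation}
With $\nu=N^{-2}$, the unknown $u_k(s)=e^{-iTs\omega_k}U_k(Ts)$ solves $u'=B_s(u,u)$. The homogeneous terms of its Duhamel series are
\begin{equation}\label{um}
u_1=u(0),\qquad u_m(\tau)=\sum_{m'+m''=m}\int_0^\tau B_s\big(u_{m'}(s),u_{m''}(s)\big)\,\dd s .
\end{equation}

We write $\jb x=(1+x^2)^{1/2}$. Vectors carry the $\ell^2$ norm and matrices the operator norm, and $\|\cdot\|_{L^p}$ is the $L^p$ norm of these quantities on the probability space. Implicit constants depend only on $\eta,\D,\psi,n_0$, and on the test function when there is one. We always assume that $T$ is large in terms of these data and of $\beta$.

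\section{Wave kinetic equation and main results}

Write $p=k-j$ and $\dd\Sigma=\delta(\Omega(j,p))\,\dd j$. The kinetic equation is $\partial_\tau n=\mathcal C(n)$, where
\begin{equation}\label{WK}
\mathcal C(n)(k)=4\pi\int\big(\psi(k)\psi(j)\psi(p)\big)^2k_x\big[k_x\,n(j)n(p)-p_x\,n(k)n(j)-j_x\,n(k)n(p)\big]\dd\Sigma .
\end{equation}
Up to the unit of time, this is the equation written in \cite{Faou} for $n(k)/|k_x|$.

We use the coordinates of \cite{ZS}. With $\kappa=\sqrt{3/\eta}$, every $k$ with $k_x\ne0$ can be written uniquely as
\[
k=k_{ab}:=\big(a-b,\ \kappa(a^2-b^2)\big),\qquad\text{and then}\qquad\omega_k=4(a^3-b^3).
\]
Put $n_{ab}=n(k_{ab})$, $\psi_{ab}=\psi(k_{ab})$ and $\gamma=4\pi\kappa/3$. As we check in Section \ref{secgeo},
\begin{equation}\label{WKab}
\mathcal C(n)_{ab}=\gamma\,\mathrm{sign}(a-b)\int(\psi_{ab}\psi_{ac}\psi_{cb})^2\big[(a-b)n_{ac}n_{cb}-(c-b)n_{ab}n_{ac}-(a-c)n_{ab}n_{cb}\big]\dd c .
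\end{equation}
Thus $\mathcal C$ is a bounded quadratic map on $C(\overline\D)$. The kinetic equation has a unique local solution
\[
n^{\rm kin}(\tau)=n_0+\tau\,\mathcal C(n_0)+\tau^2n_2^{\rm kin}+\mathcal O(\tau^3),\qquad n_2^{\rm kin}=\tfrac12\,\mathcal C'(n_0)\,\mathcal C(n_0).
\]

\begin{theorem}\label{th1}
Under Hypothesis \ref{hyp}, there exist $\tau_0>0$ and functions $n_r\in L^\infty(\D)$, $r\ge1$, with the following properties. The series $n(\tau)=\sum_{r\ge0}\tau^rn_r$ converges absolutely in $L^\infty(\D)$ for $\tau\in[0,\tau_0]$. For every continuous function $f$ on $\R^2$,
\[
\sup_{0\le\tau\le\tau_0}\Big|\frac1{N^2}\sum_{k\in\D_N}f(k)\,\E|U_k(\tau/\varepsilon^2)|^2-\int_\D f(k)\,n(\tau,k)\,\dd k\Big|\longrightarrow0
\]
as $\varepsilon\to0$, uniformly in $N$ satisfying \eqref{regime}. Moreover $n_1=\mathcal C(n_0)$.
\end{theorem}

The second result gives $n_2$ at the wave vectors that are not reached by fewer than two interactions.

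\begin{theorem}\label{th2}
Let $\mathcal S$ be the support of $n_0$. For almost every $k_{ab}\in\D$ outside $\mathcal S\cup(\mathcal S+\mathcal S)$,
\[
n_2(k_{ab})=\frac{\gamma^2}2|a-b|\iint\big(W^{\rm kin}-W^{\rm int}\big)(\psi_{ab}\psi_{ac}\psi_{cd}\psi_{db})^2\,n_0(k_{ac})n_0(k_{cd})n_0(k_{db})\,\dd c\,\dd d,
\]
where
\[
W^{\rm kin}=|a-d|\,\psi_{ad}^4+|b-c|\,\psi_{cb}^4,\qquad
W^{\rm int}=2\,\frac{\max\big((a-d)(b-c),0\big)}{\operatorname{diam}\{a,b,c,d\}}\,\psi_{ad}^2\psi_{cb}^2 .
\]
The coefficient $n_2^{\rm kin}(k_{ab})$ is given by the same formula without $W^{\rm int}$.
\end{theorem}

For example, at $(a,b,c,d)=(2,3,1,0)$ with $\psi_{ad}=\psi_{cb}=1$, the kinetic weight is $4$ and the true weight is $4/3$.

\begin{corollary}\label{cor}
Suppose that $\psi$ is positive at the six vectors $k_{ab},k_{ac},k_{ad},k_{cb},k_{cd},k_{db}$, for some $a,b,c,d$ with $(a-d)(b-c)>0$. Then there are a spectrum $n^*$ satisfying Hypothesis \ref{hyp} and a function $f\in\mathcal G$ such that the following holds. For every spectrum $\bar n$ satisfying Hypothesis \ref{hyp}, and all $\theta\ge0$ except at most three, the initial spectrum $n_0=\bar n+\theta n^*$ gives
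\[
\int f\,\big(n(\tau)-n^{\rm kin}(\tau)\big)\,\dd k=c_\theta\,\tau^2+\mathcal O(\tau^3),\qquad c_\theta\neq0 .
\]
In particular $n(\tau)\ne n^{\rm kin}(\tau)$ for all small $\tau>0$.
\end{corollary}

\section{Geometry of the resonant manifold}\label{secgeo}

The coordinates of $k=k_{ab}$ are
\[
a(k)=\frac12\Big(\frac{k_y}{\kappa k_x}+k_x\Big),\qquad b(k)=\frac12\Big(\frac{k_y}{\kappa k_x}-k_x\Big).
\]
We have $a(-k)=b(k)$ and $\dd k=2\kappa|k_x|\,\dd a\,\dd b$. If $k=j+p$ and $k_xj_xp_x\neq0$, a direct computation gives
\begin{gather}
\Omega(j,p)=-\frac{12j_xp_x}{k_x}\big(b(j)-a(p)\big)\big(a(j)-b(p)\big),\label{factor}\\
a(k)-a(j)=-\frac{p_x}{k_x}\big(b(j)-a(p)\big),\qquad b(k)-b(p)=\frac{j_x}{k_x}\big(b(j)-a(p)\big).\label{faces}
\end{gather}
The last two factors in \eqref{factor} differ by $k_x$, and their sum is $(j_y/j_x-p_y/p_x)/\kappa$. For $k=k_{ab}$, the resonant manifold therefore consists of the two curves $j=k_{ac}$ and $j=k_{cb}$. Near the first, $\Omega=-12j_xk_x(a(j)-a)$ to leading order, so $\dd\Sigma=\kappa\,\dd c/(6|k_x|)$. The second is symmetric, and \eqref{WKab} follows.

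The function $\Omega$ is invariant under the shears
\[
S_hk=(k_x,k_y+hk_x).
\]
Fix a bounded open set $\D'=-\D'$, at positive distance from $\{k_x=0\}$, which contains $S_h\overline\D$ for $|h|\le1$. A \emph{triad} is a triple of vectors of $\D'$ with zero sum. Its \emph{phase} is the sum of the three frequencies.

We shall meet configurations of $r=1$ or $r=2$ triads. For $r=1$, the three vectors are called \emph{legs}. For $r=2$, the triads are $(l_1,l_2,-q)$ and $(l_3,l_4,q)$, and the legs are $l_1,\dots,l_4$. We denote the phases by $\Omega_i$, and the largest $|\Omega_i|$ by $\Omega_*$.

\begin{lemma}\label{geo}
There are constants $c_0,C_0>0$ with the following properties.
\begin{itemize}
\item[(i)] If the phase of a triad has modulus at most $c_0$, the slopes $l_y/l_x$ of its vectors differ pairwise by at least $c_0$.
\item[(ii)] Fix one vector of a triad and the component $l_x$ of a second one. The phase is then a quadratic polynomial in $l_y$, whose leading coefficient is bounded away from zero. Its derivative is bounded away from zero where its modulus is at most $c_0$.
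\item[(iii)] If $\Omega_*\le\vartheta\le c_0$, each triad has a cyclic order such that $|b(l)-a(l')|\le C_0\vartheta$ whenever $l'$ follows $l$. For $r=2$, these orders induce a cyclic order of the four legs with the same property, in which legs of the same triad are neighbours.
\end{itemize}
\end{lemma}

\begin{proof}
If the phase is small, one of the two factors in \eqref{factor} is $\mathcal O(\Omega)$ and the other is close to $\pm k_x$. Their sum is then bounded away from zero, which gives (i). Part (ii) follows from (i) and $\partial\omega_l/\partial l_y=2\eta\, l_y/l_x$. If the small factor is $b(j)-a(p)$, then \eqref{faces} gives (iii) for the order $(j,p,-k)$. The other case is symmetric. Finally, the orders $(l_1,l_2,-q)$ and $(l_3,l_4,q)$ combine into $(l_1,l_2,l_3,l_4)$, because $a(-q)=b(q)$ and $b(-q)=a(q)$.
\end{proof}

We shall also use the following elementary bound. If $Q$ is a real quadratic polynomial whose leading coefficient has modulus at least $\rho$, then
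\begin{equation}\label{sublevel}
\int_\R\jb{LQ(y)}^{-1}\dd y\lesssim(L\rho)^{-1/2}.
\end{equation}

\section{Iterated integrals with Gaussian arguments}\label{secgauss}

In this section and the next, we work on the auxiliary lattice
\[
\Lambda=\frac{\Z}{N_1}\times\frac{\Z}{N_1^2},\qquad N_1=N^{10},\qquad\nu=N_1^{-3}.
\]
It contains $\Z^2/N$, and it is invariant under $S_h$ for $h\in\Z/N_1$. We return to $\Z^2/N$ in Section \ref{seclimit}. Set
\[
M=\lceil\log^2T\rceil,\qquad P=2M,\qquad\rho=T^{-1/20},\qquad\alpha=\tfrac25 .
\]

A \emph{symbol} is a function of $(j,p)$ with $C^2$ norm $\mathcal O(1)$, supported where $j,p,j+p\in\D'$. For an interval $I\subset[0,1]$, let
\[
B_I=\int_IB_s\,\dd s,\qquad C_I(u,v,w)=\iint_{s'<s,\ s,s'\in I}B_s\big(u,B_{s'}(v,w)\big)\,\dd s'\dd s .
\]
In this section $B_s$ and $B_{s'}$ may be defined by \eqref{B} with arbitrary symbols $\chi$ and $\chi'$. Let $\xi,\xi'$ be independent standard real Gaussian vectors indexed by $\Lambda\cap\D'$.

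\begin{proposition}\label{gauss}
Let $Y$ be the random matrix obtained by inserting $\xi$ in one argument of $B_I$ (the case $r=1$), or $\xi$ and $\xi'$ in two arguments of $C_I$ (the case $r=2$). Then $\|Y\|_{L^P}\lesssim|I|^{r\alpha}$.
\end{proposition}

The wave vectors of the arguments, together with the opposite of the output wave vector, are the legs of a configuration of $r$ triads. Up to a power of $i$, the coefficient of this configuration is
\[
A=\sqrt{\nu T}\,\chi\int_Ie^{iTs\Omega_1}\dd s\quad(r=1),\qquad A=\nu T\chi\chi'\,\Theta(\Omega_1,\Omega_2)\quad(r=2),
\]
where $\Theta(x,y)=\iint_{s'<s,\ s,s'\in I}e^{iT(sx+s'y)}\dd s'\dd s$. With $L=T|I|$, the first integral is $\mathcal O(|I|\jb{L\Omega_1}^{-1})$. Integrating first in the variable with the larger frequency, we also find
\begin{equation}\label{theta}
|\Theta(\Omega_1,\Omega_2)|\lesssim\frac{|I|^2}{\jb{L\Omega_*}}\Big(\frac1{\jb{L\Omega_1}}+\frac1{\jb{L\Omega_2}}+\frac1{\jb{L(\Omega_1+\Omega_2)}}\Big).
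\end{equation}
These majorants vary by a bounded factor on each cell of $\Lambda$. We may therefore estimate their sums by integrals.

\subsection{Reduction to deterministic matrices}
In the Gaussian $L^2$ space, multiplication by $\xi_l$ equals $\partial_l+\partial_l^*$, and $[\partial_l,\partial_{l'}^*]=\mathbf 1_{l=l'}$. On the space $\mathfrak F$ of polynomials of degree at most $P$, we have $\sum_l\|\partial_lf\|^2\le P\|f\|^2$.

\begin{lemma}\label{fock}
Let $A_l:H\to H'$ be operators between Hilbert spaces, and let $\mathbf A:H\to H'\otimes\ell^2$ be the column $(A_l)_l$. Let $\Pi_i$ be orthogonal projections of $H'$ whose sum is the identity. Suppose that for each $l$, we have $\Pi_iA_l\neq0$ for at most three indices $i$. Then, on $H\otimes\mathfrak F$,
\[
\Big\|\sum_lA_l\otimes\partial_l^*\Big\|^2\le\|\mathbf A\|^2+3P\max_i\|\Pi_i\mathbf A\|^2 .
\]
\end{lemma}

\begin{proof}
Let $J_i=\{l:\Pi_iA_l\ne0\}$. By the commutation relation and the Cauchy--Schwarz inequality,
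\begin{align*}
\Big\|\sum_l\Pi_iA_l\partial_l^*f\Big\|^2&=\sum_l\|\Pi_iA_lf\|^2+\sum_{l,l'\in J_i}\big(\Pi_iA_l\partial_{l'}f,\ \Pi_iA_{l'}\partial_lf\big)\\
&\le\|\Pi_i\mathbf Af\|^2+\|\Pi_i\mathbf A\|^2\sum_{l\in J_i}\|\partial_lf\|^2 .
\end{align*}
It remains to sum over $i$.
\end{proof}

The two legs that index the rows and the columns of $Y$ are called \emph{heads}, and the others \emph{Gaussian legs}. A \emph{cut} $\cut$ is a partition of the legs into two sides, each containing one head. It turns $A$ into a deterministic matrix $A_\cut$, with rows indexed by one side and columns by the other.

Let $\mathbb A_\cut$ be obtained from $Y$ by replacing each Gaussian variable by $\partial^*$ if its leg is on the side of the rows, and by $\partial$ otherwise. We compress it to polynomials of degree at most $P$ in each of $\xi$ and $\xi'$. The compression of $Y$ is then $\sum_\cut\mathbb A_\cut$.

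We have $\E\|Y\|^P\le\E\operatorname{tr}(Y^*Y)^{P/2}$. Each diagonal term on the right is a matrix element between constant polynomials, and is unchanged by the compression. The number of these terms is $\mathcal O(N_1^3)\le2^P$. Hence
\begin{equation}\label{cuts}
\|Y\|_{L^P}\le2\sum_\cut\|\mathbb A_\cut\|.
\end{equation}
We apply Lemma \ref{fock} once for each Gaussian leg, passing to the adjoint for legs on the side of the columns. With a single projection, this gives
\begin{equation}\label{crude}
\|\mathbb A_\cut\|\lesssim P^{r/2}\|A_\cut\| .
\end{equation}

To remove the factor $P$, we say that a Gaussian leg $l$ is \emph{tied} to a leg $l'$ of the same side if $|\phi(l)-\phi'(l')|\le\rho$ on the support of $A$, for some real functions $\phi,\phi'$. The \emph{local pieces} $A^{\rm loc}$ of this tie are the restrictions of $A$ to the sets $\phi'(l')\in[i\rho,(i+1)\rho)$, $i\in\Z$. Suppose that every Gaussian leg is tied to the head of its side, or to a leg that is itself tied to this head. Then
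\begin{equation}\label{tied}
\|\mathbb A_\cut\|\lesssim\|A_\cut\|+P\max\|A^{\rm loc}_\cut\| .
\end{equation}
Indeed, apply Lemma \ref{fock} first to a leg tied to a head, with the projections that define the local pieces. This leg becomes a row or column index, so it can serve in the projections for the second leg. The error term of the first step is bounded by \eqref{crude}. Both \eqref{crude} and \eqref{tied} hold for any coefficient $A$, in particular for its restrictions.

\subsection{Proof of Proposition \ref{gauss}}
A cut is \emph{direct} if one side is a single leg, or if $r=2$ and each side consists of the two legs of one triad. Otherwise it is \emph{crossed}. We label a crossed cut as $\{l_1,l_3\}\,|\,\{l_2,l_4\}$, and we set $K=l_1+l_3$.

\medskip\noindent\emph{Step 1: bounds in absolute value.}
For a direct cut, $A_\cut$ is block diagonal with respect to the sum of the vectors of one side. This sum is, up to sign, a leg or $q$, and we call it the root. We bound each block by its Hilbert--Schmidt norm. The sum is taken triad by triad, starting from the root. In each triad one vector is known and one leg is summed.

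Let $\vartheta\le c_0$ and $L\ge1$. On $\{\Omega_*\le\vartheta\}$, Lemma \ref{geo}(ii) allows us to use the phases as variables in place of the $y$-components. On the complement we use \eqref{theta} and \eqref{sublevel}. For each block, this gives
\begin{equation}\label{HS}
\sum_{\Omega_*\le\vartheta}|A|^2\lesssim|I|^r,\qquad\sum_{\Omega_*>\vartheta}|A|^2\lesssim|I|^r\vartheta^{-2}L^{-1/2}.
\end{equation}
The first bound gains a factor $\rho$ if the $x$-component of a summed leg is confined to an interval of length $\mathcal O(\rho)$. This interval may depend on the known vector. For $L\le1$, we have trivially $\sum|A|^2\lesssim(T|I|^2)^r\le|I|^r$.

For a crossed cut, fix $l_2$ and $l_4$. Since $|\Theta|\lesssim|I|^2\jb{L\Omega_1}^{-1}$, Lemma \ref{geo}(ii) gives
\begin{equation}\label{schur}
\sum_{l_1}|A|\lesssim|I|\log T .
\end{equation}
This bound also gains a factor $\rho$ if $(l_1)_x$ is confined to an interval of length $\mathcal O(\rho)$. The same holds with the two sides exchanged.

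By Schur's test, $\|A_\cut\|\lesssim|I|^{r/2}\log T$ for every cut. With \eqref{cuts} and \eqref{crude}, this proves the proposition when $|I|\le T^{-1/2}$. From now on $L\ge T^{1/2}=\rho^{-10}$, and we take $\vartheta=\rho^2/C_0$. We shall show that $\|\mathbb A_\cut\|\lesssim|I|^{r/2}$.

\medskip\noindent\emph{Step 2: direct cuts.}
By \eqref{HS} and \eqref{crude}, the region $\Omega_*>\vartheta$ contributes $\mathcal O(P\rho^{1/2}|I|^{r/2})$. We split the remaining region into at most four parts, according to the cyclic order of Lemma \ref{geo}(iii). In each part, the legs of each side are consecutive, and neighbours on the same side are tied by $|b(l)-a(l')|\le\rho$. So \eqref{tied} applies.

In a local piece, the restricted quantity is, up to $\mathcal O(\rho)$, one of the coordinates $a(l),b(l)$ of a summed leg $l$. The other coordinate of $l$ is within $\rho$ of a coordinate of the known vector of its triad. Thus $l_x=a(l)-b(l)$ is confined to an interval of length $\mathcal O(\rho)$. It follows that $\|\mathbb A_\cut\|\lesssim(1+P\rho^{1/2})|I|^{r/2}$.

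\medskip\noindent\emph{Step 3: ties for crossed cuts.}
Let $l$ be the head and $j$ the Gaussian leg of the side $\{l_1,l_3\}$. We partition the values of $(l,j)$ into four regions:
\begin{itemize}
\item[(0)] $|K_x|\le\rho$;
\item[(1)] $|K_x|>\rho$ and $|b(l)-a(j)|\le\rho^2$;
\item[(2)] $|K_x|>\rho$ and $|a(l)-b(j)|\le\rho^2$;
\item[(3)] the rest.
\end{itemize}
In regions (0), (1) and (2), the leg $j$ is tied to $l$, and the local pieces restrict $l_x$, $b(l)$ and $a(l)$ respectively. By \eqref{faces}, we have $a(l)=a(K)+\mathcal O(\rho)$ in region (1), and $b(l)=b(K)+\mathcal O(\rho)$ in region (2). So for fixed $K$, every local piece confines $l_x$ to an interval of length $\mathcal O(\rho)$. By \eqref{schur}, its norm is $\mathcal O(\rho^{1/2}|I|\log T)$.

The whole of region (3) obeys the same bound. To see this, fix $l_2$ and $l_4$. If $\Omega_*\le\vartheta$, the legs $l_1$ and $l_3$ cannot be neighbours in the cyclic order. Then $l_1$ lies between $l_2$ and $l_4$, so $(l_1)_x$ is within $2\rho^2$ of one of two values, and \eqref{schur} gains a factor $\rho$. If $\Omega_*>\vartheta$, note that $\Omega_1+\Omega_2=\omega_{l_1}+\omega_{K-l_1}+\omega_{l_2}+\omega_{l_4}$. This is a quadratic polynomial in $(l_1)_y$ with leading coefficient of size $|K_x|>\rho$. By \eqref{theta} and \eqref{sublevel}, the sum of $|A|$ over this part is $\lesssim|I|\rho^{-2}(L\rho)^{-1/2}\le\rho|I|$.

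We partition the other side in the same way. These restrictions multiply $A_\cut$ by projections on the left and on the right, so they do not increase its norm. By \eqref{crude} and \eqref{tied},
\[
\|\mathbb A_\cut\|\lesssim\|A_\cut\|+P\rho^{1/2}|I|\log T .
\]

\medskip\noindent\emph{Step 4: the bound $\|A_\cut\|\lesssim|I|$ for crossed cuts.}
Fix $K$, and use $l_1$ and $l_2$ as variables. Up to an error $\mathcal O(T^2|I|^2/N_1)$, the norm of this block is that of the integral operator on $L^2(\R^2)$ with kernel $T\chi\chi'\Theta$.

Let $\zeta$ be a smooth function supported in $(-c_0,c_0)$ and equal to $1$ near $0$. By \eqref{theta}, the kernel multiplied by $1-\zeta(\Omega_1)\zeta(\Omega_2)$ is pointwise $\mathcal O(|I|)$, with bounded support. For the remaining part, put $\varphi=\chi\chi'\zeta(\Omega_1)\zeta(\Omega_2)$ and write
\[
s\Omega_1+s'\Omega_2=s(\omega_{l_1}+\omega_{l_3})+s'(\omega_{l_2}+\omega_{l_4})+(s-s')\Phi,\qquad\Phi=\omega_{l_2}-\omega_{K-l_1}-\omega_{l_1+l_2}.
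\]
The first two terms give unitary multiplications in $l_1$ and in $l_2$. We absorb them, together with $\mathbf 1_I(s)$ and $\mathbf 1_I(s')$, in the two test functions. What is left is a convolution in time. Insert $e^{-\lambda T(s-s')}$ with $\lambda\downarrow0$, and apply Plancherel's theorem in time. The norm is at most $|I|$ times the supremum over $\operatorname{Im}z<0$ of the norm of the operator with kernel $\varphi/(\Phi-z)$.

The $x$-components range over a bounded set, so we may fix them. Let $y,y'$ be the $y$-components of $l_1,l_2$. By Lemma \ref{geo}(i), both $\partial_y\Phi$ and $\partial_{y'}\Phi$ are bounded away from zero on the support of $\varphi$. Take a partition of unity into squares of small fixed size. On each square, either $|\Phi-\operatorname{Re}z|\gtrsim1$, or the set $\{\Phi=\operatorname{Re}z\}$ is locally a graph $y'=\theta(y)$ with $\theta$ bi-Lipschitz. In the second case, Taylor's formula gives
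\[
\frac{\varphi}{\Phi-z}=\frac{\varphi_1(y)}{y'-\theta(y)+i\lambda_1(y)}+\mathcal O(1)
\]
on the square, with $\varphi_1$ bounded and $\lambda_1$ real and non-zero. The maximal Cauchy integral $\sup_{\lambda\ne0}|\int f(y')(y'-\theta+i\lambda)^{-1}\dd y'|$ is bounded on $L^2(\R)$, by the Hardy--Littlewood maximal theorem for $H^2$. So the operator is bounded, uniformly in $z$ and $K$. This proves Proposition \ref{gauss}. \qed

\section{Iterated Duhamel formula}\label{secduhamel}

\subsection{A space of polynomial maps}
We extend $g$ to $\Lambda\cap\{k_x\ne0\}$, and we introduce a second family of variables $z_k$. Let $\mathcal X_m$ be the space of families $F=(F_k)$, with finitely many non-zero terms, such that $F_k$ is a homogeneous polynomial of degree $m$ in $(g,z)$ and the indices in each of its monomials add up to $k$.

Random quantities are always evaluated at $z=0$. By Wick's formula, $\E F_k=0$, and $\E F_kF'_j=0$ unless $j=-k$. Let $DF$ be the Jacobian matrix with respect to $(g,z)$. For $m\le M$, set
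\[
|F|_m=\|DF\|_{L^{P/m}} .
\]
The Gaussian Poincar\'e inequality gives $\|F_k\|_{L^2}\lesssim|F|_m$.

For $h\in\Z/N_1$, let $(\sigma_hF)_k$ be the polynomial $F_{S_hk}$ in which each variable of index $j$ is replaced by that of index $S_{-h}j$. The law of $g$ is invariant under shears, so $|\sigma_hF|_m=|F|_m$. We define the seminorm
\[
\|F\|_m=|F|_m+\sup_{h\in\Z/N_1,\ 0<|h|\le1}|h|^{-1/2}\,|\sigma_hF-F|_m .
\]
Let $\mathcal X=\bigoplus_{m=1}^M\mathcal X_m$, with $\|F\|_{\mathcal X}=\sum_m\|F_m\|_m$. The maps $B_s$, $B_I$ and $C_I$ act on $\mathcal X$, with the convention that terms of degree larger than $M$ are discarded.

\begin{proposition}\label{algebra}
With the symbol $\chi$ of the equation, and for every interval $I\subset[0,1]$,
\begin{align*}
\|B_I(F,F')\|_{\mathcal X}&\lesssim|I|^{\alpha}\|F\|_{\mathcal X}\|F'\|_{\mathcal X},\\
\|C_I(F,F',F'')\|_{\mathcal X}&\lesssim|I|^{2\alpha}\|F\|_{\mathcal X}\|F'\|_{\mathcal X}\|F''\|_{\mathcal X}.
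\end{align*}
\end{proposition}

The proof needs two lemmas. The first compares the elements of $\mathcal X_m$ with Gaussian vectors.

\begin{lemma}\label{pisier}
Let $F\in\mathcal X_m$ and $F'\in\mathcal X_{m'}$, with $m+m'\le M$. If $\mathcal A$ is a linear, respectively bilinear, map with matrix values, then
\begin{align*}
\|\mathcal A(F)\|_{L^{P/m}}&\lesssim|F|_m\,\|\mathcal A(\xi)\|_{L^P},\\
\|\mathcal A(F,F')-\E\mathcal A(F,F')\|_{L^{P/(m+m')}}&\lesssim|F|_m|F'|_{m'}\,\|\mathcal A(\xi,\xi')\|_{L^P}.
\end{align*}
\end{lemma}

\begin{proof}
Let $g'$ be an independent copy of $g$. The Maurey--Pisier inequality \cite[Theorem 2.2]{Pis} states that, for a polynomial $Z$ with values in a normed space and for $p\ge1$,
\[
\|Z(g)-\E Z\|_{L^p}\le\tfrac\pi2\,\|DZ(g)g'\|_{L^p}.
\]
Given $g$, the vector $D_gF\,g'$ is centred Gaussian. Its covariance is at most that of $\|DF\|(\xi+i\xi')$, so the latter vector has the law of the former plus an independent centred Gaussian vector. By Jensen's inequality, for every complex seminorm $[\,\cdot\,]$,
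\begin{equation}\label{compare}
\big\|[D_gF\,g']\big\|_{L^p(g')}\le2\,\|DF\|\,\big\|[\xi]\big\|_{L^p}.
\end{equation}
Since $\E F=0$, we obtain $\|[F]\|_{L^{P/m}}\le\pi|F|_m\|[\xi]\|_{L^P}$. This contains the first claim.

For the second, let $p=P/(m+m')$. We must bound $\mathcal A(D_gF\,g',F')$ and a symmetric term in $L^p$. Put $[v]=\|\mathcal A(\xi,v)\|_{L^p(\xi)}$. By \eqref{compare} and H\"older's inequality, the first term is at most $2|F|_m\|[F']\|_{L^{P/m'}}$. We conclude by applying the first part to this seminorm.
\end{proof}

The expectation subtracted in Lemma \ref{pisier} contains the nonlinear frequency shift, which is a principal value. This is the only place where we need regularity along the shears.

\begin{lemma}\label{mean}
Suppose that $|e(j)|\le1$ and $|e(S_hj)-e(j)|\le|h|^{1/2}$, for $j\in\Lambda$ and $h\in\Z/N_1$ with $|h|\le1$. For a symbol $\tilde\chi$, let
\[
\mu(k)=\nu T\sum_je(j)\,\tilde\chi(j,k)\,\Theta\big(\pm\Omega(j,k),\mp\Omega(j,k)\big).
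\]
Then $|\mu(k)|\lesssim|I|$, and $|\mu(S_hk)-\mu(k)|\lesssim|I|\,|h|^{1/2}$ for the same $h$.
\end{lemma}

\begin{proof}
We have $T\Theta(x,-x)=|I|\,\mathcal K(x)$, with
\[
\mathcal K(x)=\int_0^L\Big(1-\frac tL\Big)e^{itx}\dd t=\frac ix+\frac{1-e^{iLx}}{Lx^2}.
\]
Uniformly in $L$, we have $|\mathcal K|\lesssim|x|^{-1}$ and $|\mathcal K'|\lesssim|x|^{-2}$. The real part of $\mathcal K$ is non-negative with integral $\pi$, and the imaginary part is odd.

The set $\Lambda\cap\D'$ is covered by $\mathcal O(N_1^2)$ disjoint orbits $\{S_\theta j:\theta\in\Z/N_1\}$. Since $\nu=N_1^{-3}$ and $\Omega$ is invariant under shears, it is enough to estimate, for one orbit,
\[
\frac1{N_1}\sum_\theta e(S_{\theta+h}j)\,\mathcal K_h(\theta),\qquad
\mathcal K_h(\theta)=\tilde\chi(S_{\theta+h}j,S_hk)\,\mathcal K\big(\pm\Omega(S_\theta j,k)\big).
\]
The kernels $\mathcal K_0$ and $(\mathcal K_h-\mathcal K_0)/h$ are products of $\mathcal K(\pm\Omega)$ by an amplitude with bounded support and bounded $C^1$ norm. On this support, $\Omega$ has at most two zeros in $\theta$. They are simple and separated, by \eqref{factor}.

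Near a zero $\theta_0$, each of these kernels is $\mathcal O(|\theta-\theta_0|^{-1})$, and its derivative is $\mathcal O(|\theta-\theta_0|^{-2})$. Its integrals over intervals centred at $\theta_0$ are $\mathcal O(1)$, as one sees by taking $\Omega$ as variable. Away from the zeros it is bounded. Convolution with such a kernel is bounded on the H\"older space $C^{1/2}(\R)$. This is Privalov's classical estimate, obtained by splitting the integral at $|\theta-\theta_0|=2|h|$.

We apply it to the linear interpolation of $\theta\mapsto e(S_\theta j)$. At the points of $\Z/N_1$, the sum and the integral differ by a discrete convolution of $e$ with a sequence of $\ell^1$ norm $\mathcal O(T^2/N_1)$. This difference satisfies both bounds as well.
\end{proof}

\begin{proof}[Proof of Proposition \ref{algebra}]
We may assume that the arguments are homogeneous. We have
\[
DB_I(F,F')=B_I(F,\cdot)\,DF'+B_I(\cdot,F')\,DF .
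\]
Lemma \ref{pisier}, Proposition \ref{gauss} and H\"older's inequality give $|B_I(F,F')|_{m+m'}\lesssim|I|^\alpha|F|_m|F'|_{m'}$, for any symbol. Next, $\sigma_hB_I(F,F')$ is obtained by replacing $F,F',\chi$ by $\sigma_hF,\sigma_hF',\chi_h$, where $\chi_h(j,p)=\chi(S_hj,S_hp)$. Both $\chi_h$ and $(\chi_h-\chi)/h$ are symbols. The first estimate follows by changing one factor at a time.

Similarly, $DC_I(F,F',F'')$ is a sum of three terms of the form $\mathcal A(F,F')\,DF''$, with the arguments permuted. The contribution of $\mathcal A(F,F')-\E\mathcal A(F,F')$ is treated as above.

The expectation vanishes if $F$ and $F'$ are both in the inner product $B_{s'}$, since their wave vectors would add up to zero. Otherwise it is the diagonal matrix $\mu$ of Lemma \ref{mean}, with $e(j)=\E F_jF'_{-j}$ up to the sign of $j$. The function $e$ satisfies the hypotheses of that lemma up to a factor $C\|F\|_m\|F'\|_{m'}$, because $e(S_hj)=\E(\sigma_hF)_j(\sigma_hF')_{-j}$. Finally, $\sigma_h$ changes $\mu\,DF''$ into $(\mu\circ S_h)\,D\sigma_hF''$. So Lemma \ref{mean} gives the required bounds.
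\end{proof}

\subsection{The a priori estimate}
Let $\tilde\psi$ be a smooth function with compact support in $\{k_x\neq0\}$, equal to $1$ on $\D$. Define $u_m\in\mathcal X_m$ by \eqref{um}, with
\[
u_{1,k}=\sqrt{n_0(k)}\,g_k+\tilde\psi(k)\,z_k .
\]
Derivatives in $z$ are thus derivatives with respect to the initial data. The function $\sqrt{n_0}$ is Lipschitz, because $n_0$ is non-negative with bounded second derivatives. Hence $\|u_1\|_1\lesssim1$.

\begin{proposition}\label{apriori}
There is $\tau_0\in(0,1]$, independent of $T$ and $N$, such that for $m\le M$ and $\tau,\tau'\in[0,\tau_0]$,
\[
\|u_m(\tau)\|_m\lesssim8^{-m},\qquad\|u_m(\tau)-u_m(\tau')\|_m\lesssim8^{-m}|\tau-\tau'|^\alpha .
\]
\end{proposition}

\begin{proof}
We follow Davie \cite{Davie}. The path $v_s=\sum_{m\le M}8^mu_m(s)$ solves $v'=B_s(v,v)$ in $\mathcal X$. Write $B_{st}$ and $C_{st}$ for $I=[s,t]$, and set
\[
R_{st}=v_t-v_s-B_{st}(v_s,v_s)-2C_{st}(v_s,v_s,v_s),\qquad
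\varrho(\tau)=\sup_{0\le s<t\le\tau}\frac{\|R_{st}\|_{\mathcal X}}{(t-s)^{3\alpha}} .
\]
For fixed $T$, the path $v$ is smooth in a finite-dimensional space and $R_{st}=\mathcal O((t-s)^2)$. So $\varrho$ is continuous and tends to $0$ at $0$.

Suppose that $\tau\le1$ and $\tau^\alpha\varrho(\tau)\le1$. Taking $s=0$ in the definition of $R_{st}$, Proposition \ref{algebra} gives $\|v_t\|_{\mathcal X}\lesssim1$ on $[0,\tau]$. For general $s$ it then gives
\[
\|v_t-v_s\|_{\mathcal X}\lesssim(t-s)^\alpha,\qquad\|v_t-v_s-B_{st}(v_s,v_s)\|_{\mathcal X}\lesssim(t-s)^{2\alpha}.
\]
Let $r=(s+t)/2$. The map $B_s$ is symmetric, and $C_{st}=C_{sr}+C_{rt}+B_{rt}(\cdot,B_{sr}(\cdot,\cdot))$. Therefore
\begin{multline*}
R_{st}-R_{sr}-R_{rt}=2B_{rt}\big(v_s,\,v_r-v_s-B_{sr}(v_s,v_s)\big)+B_{rt}(v_r-v_s,v_r-v_s)\\
+2C_{rt}(v_r,v_r,v_r)-2C_{rt}(v_s,v_s,v_s).
\end{multline*}
The right-hand side is $\mathcal O((t-s)^{3\alpha})$. Thus $\varrho(\tau)\le2^{1-3\alpha}\varrho(\tau)+C$. Since $3\alpha>1$, we get $\varrho(\tau)\le C_1$. Choose $\tau_0\le1$ with $C_1\tau_0^\alpha\le\frac12$. By continuity, the assumption holds up to $\tau_0$, and so do the bounds on $v$.
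\end{proof}

\section{The continuous limit}\label{seclimit}

\subsection{Change of lattice}
On either of the lattices $\Lambda$ and $\Z^2/N$, consider the moments
\begin{equation}\label{moments}
\E\,u_{m,k}(\tau)\overline{u_{m',k}(\tau)}\qquad\text{and}\qquad\sum_j\E\Big|\frac{\partial u_{m,k}(\tau)}{\partial z_j}\Big|^2,\qquad m,m'\le M .
\end{equation}
The first vanishes if $m+m'$ is odd. Otherwise, let $m+m'=2r+2$.

Expand $u_m$ and $u_{m'}$ in binary trees, and apply Wick's formula to the leaves. There are $r+1$ pairs of leaves. At least one pair joins the two trees, because $k\ne0$, and its wave vector is determined by $k$ and the other pairs. The moment is therefore a sum of at most $(CM)^{CM}$ terms
\begin{equation}\label{diagram}
T^r\int\dd s\ \nu^r\!\!\sum_{k_1,\dots,k_r}\varphi(k,k_1,\dots,k_r)\,\exp\Big(iT\sum_vs_v\Omega_v\Big).
\end{equation}
Here $v$ runs over the $2r$ vertices. Each time $s_v$ lies between $0$ and the time of the parent vertex, or $\tau$ for a root. The amplitude $\varphi$ is, up to sign, a product of factors $\chi$ and $n_0$. Their arguments, and those of the phases $\Omega_v$, are linear combinations of $k,k_1,\dots,k_r$ with bounded coefficients. The second moment in \eqref{moments} has the same form, with one factor $n_0$ omitted.

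None of these functions depends on the lattice. Let $\Gamma_{m,m'}(\tau,k)$ be the expression obtained for the first moment when $\nu^r\sum$ is replaced by an integral.

\begin{lemma}\label{poisson}
For $\tau\le1$ and on either lattice, replacing the sums by integrals changes the moments \eqref{moments} by at most $\exp(-\log^3T)$. The same is true if the sum $\nu\sum_kf(k)$ is included, for a fixed $f\in\mathcal G$ and $T$ large.
\end{lemma}

\begin{proof}
By Poisson's formula, the error is a sum of values of the Fourier transform of the summand. They are taken at the non-zero points $x$ of a rectangular lattice of dimension at most $2M$, whose spacings are at least $N$.

Let $J=\lceil\log^3T\rceil$. The summand has $\mathcal O(M)$ factors. The derivative of order $J'\le J$ of each factor in one coordinate is at most $C(CTJ^2)^{J'}$, by the Gevrey bounds and the analyticity of the phases. We integrate by parts $J$ times in the direction of the largest component of $x$. The Fourier transform is then at most $C^M(CMJ^2T/|x|_\infty)^J$.

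Since $N\ge T^{1+\beta/2}$, the sum over $x$ is at most $T^{-\beta J/4}$. This is smaller than $\exp(-\log^3T)$ even after multiplication by $(CM)^{CM}T^M$.
\end{proof}

Since $\Z^2/N\subset\Lambda$, Proposition \ref{apriori} and Lemma \ref{poisson} give bounds on the original lattice. For $k\in\D_N$, $m\le M$ and $\tau\le\tau_0$,
\begin{equation}\label{square}
\E|u_{m,k}(\tau)|^2+\sum_j\E\Big|\frac{\partial u_{m,k}(\tau)}{\partial z_j}\Big|^2\lesssim8^{-2m}.
\end{equation}

\subsection{The remainder}

\begin{lemma}\label{remainder}
On $\D_N$, let $w=\sum_{m\le M}u_m$. Then $\sup_{\tau\le\tau_0}\|u(\tau)-w(\tau)\|_{L^2}$ tends to $0$ faster than any power of $T$.
\end{lemma}

\begin{proof}
Let $W=D_zw$, a square matrix with $W(0)=\mathrm{Id}$, and let
\[
R=w'-B_s(w,w)=-\sum_{m,m'\le M<m+m'}B_s(u_m,u_{m'}).
\]
Young's inequality gives $\|B_s(u,v)\|\lesssim\sqrt T\|u\|\|v\|$. By \eqref{square},
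\[
\E\|W'\|\lesssim\sqrt TN^2,\qquad\E\big(\|R\|+\|D_zR\|\big)\lesssim\sqrt TN^2M8^{-M}.
\]
Put $Z=2^{M/10}$, which grows faster than any power of $T$. By Markov's inequality, outside an event of probability $\mathcal O(\sqrt TN^2/Z)$,
\[
\sup_{[0,\tau_0]}\|W\|\le Z,\qquad\int_0^{\tau_0}\big(\|R\|+\|D_zR\|\big)\dd s\le4^{-M}.
\]

We bound $W^{-1}$ using the Hamiltonian structure. Let $\mathsf J=\operatorname{diag}(1/k_x)$ and $\mathsf A=2B_s(w,\cdot)$. Since $w_{-k}=\overline{w_k}$, the matrix $\mathsf J\mathsf A$ is anti-Hermitian. As $W'=\mathsf AW+D_zR$, it follows that $\|W^*\mathsf JW-\mathsf J\|\lesssim Z4^{-M}$. Hence $W$ is invertible and $\|W^{-1}\|\lesssim Z$.

Now write $u-w=Wy$. Then $y(0)=0$ and $Wy'=B_s(Wy,Wy)-R-(D_zR)y$, so
\[
\|y'\|\lesssim\sqrt TZ^3\|y\|^2+Z\|R\|+Z\|D_zR\|\,\|y\| .
\]
A continuity argument gives $\|y\|\lesssim Z4^{-M}$, and so $\|u-w\|\lesssim Z^24^{-M}$.

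On the exceptional event we use H\"older's inequality. We have $\|u\|_{L^4}\lesssim N$ by conservation of the norm. We also have $\|w\|_{L^4}\lesssim N$, by \eqref{square} and the hypercontractive bound $\|u_m\|_{L^4}\le3^{m/2}\|u_m\|_{L^2}$. Since $N$ is at most a power of $T$, the lemma follows.
\end{proof}

\subsection{Convergence of each term}

\begin{lemma}\label{limit}
Let $m+m'=2r+2$ and $f\in\mathcal G$. Then $\int f\,\Gamma_{m,m'}(\tau)\,\dd k=\tau^r\mathcal Y(\tau T)$, for a bounded function $\mathcal Y$ that does not depend on $T$. The function $\mathcal Y$ has a limit at infinity, of modulus $\lesssim8^{-m-m'}\tau_0^{-r}\|f\|_{L^1}$.
\end{lemma}

\begin{proof}
Rescaling the times in \eqref{diagram} gives the formula. Here $t^{-r}\mathcal Y(t)$ is a finite sum of integrals $\int f\varphi\exp(it\sum s_v\Omega_v)$, with times in $[0,1]$.

Take as new variables the ratio of each $s_v$ to the time of its parent. The time domain becomes a cube, with a polynomial Jacobian. The height of a uniform point on the sphere $\mathbb S^2$ is uniformly distributed, so each factor $[0,1]$ can be replaced by $\mathbb S^2$. We obtain oscillatory integrals on a manifold without boundary, with a real analytic phase and a smooth compactly supported amplitude.

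By resolution of singularities \cite[Theorem 6.3]{AGV} and a partition of unity, such an integral has an asymptotic expansion in the functions $e^{ict}t^{-p}(\log t)^q$. Here $c$ runs over finitely many critical values, $p$ over finitely many increasing arithmetic progressions, and $q$ over finitely many non-negative integers. Consequently
\begin{equation}\label{expansion}
\mathcal Y(t)=\sum_{p,q\ge0}t^p(\log t)^q\,\mathcal Y_{p,q}(t)+o(1),
\end{equation}
where the sum is finite and each $\mathcal Y_{p,q}$ is a finite linear combination of functions $e^{ict}$.

Apply Proposition \ref{apriori} and Lemma \ref{poisson} with $T=t/\tau_0$ and $N=\lceil T^2\rceil$. They give
\[
\limsup_{t\to\infty}|\mathcal Y(t)|\lesssim8^{-m-m'}\tau_0^{-r}\|f\|_{L^1},\qquad
\mathcal Y(t)-\mathcal Y(t-t_1)\to0\quad\text{for each }t_1>0,
\]
the first with a constant independent of $f$. A non-zero combination of functions $e^{ict}$ does not tend to zero. So the first property leaves only $\mathcal Y_{0,0}$ in \eqref{expansion}, and the second forces $\mathcal Y_{0,0}$ to be constant.
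\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th1}]
The class $\mathcal G$ is dense in $L^1$. By Lemma \ref{limit}, there are functions $n_r$, with $\|n_r\|_\infty\lesssim(r+1)(64\tau_0)^{-r}$, such that
\begin{equation}\label{nr}
\int f\,n_r\,\dd k=\lim_{T\to\infty}\sum_{m+m'=2r+2}\int f\,\Gamma_{m,m'}(1)\,\dd k,\qquad f\in\mathcal G .
\end{equation}
By Lemma \ref{remainder}, we may replace $\E|u_k|^2$ by $\sum_{m,m'\le M}\E\,u_{m,k}\overline{u_{m',k}}$. The terms of this sum are $\mathcal O(8^{-m-m'})$ by \eqref{square}. Tested against $f\in\mathcal G$, each term converges uniformly in $\tau$, by Lemmas \ref{poisson} and \ref{limit}. This proves the convergence for $f\in\mathcal G$. It extends to continuous $f$ because $\E|u_k|^2\lesssim1$.

It remains to compute $n_1$. Let $\mathcal F_T(x)=T|\int_0^1e^{iTsx}\dd s|^2$, which equals $2T\operatorname{Re}\Theta(x,-x)$ for $I=[0,1]$. With $p=k-j$, Wick's formula gives
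\begin{align*}
\Gamma_{2,2}(1,k)&=2\int\chi(j,p)^2\,\mathcal F_T(\Omega(j,p))\,n_0(j)n_0(p)\,\dd j,\\
2\operatorname{Re}\Gamma_{3,1}(1,k)&=-4\int\chi(j,p)\chi(k,-j)\,\mathcal F_T(\Omega(j,p))\,n_0(j)n_0(k)\,\dd j .
\end{align*}
The Fej\'er kernel $\mathcal F_T$ tends to $2\pi\delta$. By Lemma \ref{geo}(ii), the sum converges boundedly to $\mathcal C(n_0)(k)$.
\end{proof}

\section{Interference on the resonant manifold}

\begin{proof}[Proof of Theorem \ref{th2}]
Fix $k=k_{ab}\notin\mathcal S\cup(\mathcal S+\mathcal S)$. Then $n_0(k)=\mathcal C(n_0)(k)=0$, and $k-j\notin\mathcal S$ for all $j\in\mathcal S$. So only the first term of \eqref{WKab} contributes to $n_2^{\rm kin}(k)$, at both stages. This gives the stated formula for $n_2^{\rm kin}$.

For the same reason, $\Gamma_{m,m'}(1,k)=0$ when $\min(m,m')\le2$. By \eqref{nr}, we must find the limit of $\Gamma_{3,3}(1,k)$. It is enough to find it pointwise, since the integrals below are bounded by the estimates \eqref{HS}.

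With $I=[0,1]$, the coefficient of $u_{j_1}(0)u_{j_2}(0)u_{j_3}(0)$ in $u_{3,k}(1)$ is $-2\nu TQ(j_1,j_2,j_3)$, where $j_1+j_2+j_3=k$ and
\[
Q(j_1,j_2,j_3)=\chi(j_1+j_2,j_3)\,\chi(j_1,j_2)\,\Theta\big(-\Omega(j_1+j_2,j_3),-\Omega(j_1,j_2)\big).
\]
Pairings inside one tree carry the factor $n_0(k)=0$. There remain six pairings between the two trees. As $Q$ is symmetric in $(j_1,j_2)$, they give
\begin{equation}\label{G33}
\Gamma_{3,3}(1,k)=T^2\iint\Big(8|Q(j_1,j_2,j_3)|^2+16\,Q(j_1,j_2,j_3)\overline{Q(j_3,j_2,j_1)}\Big)\prod_{i=1}^3n_0(j_i)\,\dd j_1\dd j_2 .
\end{equation}

\medskip\noindent\emph{The first term.}
By \eqref{HS}, the region where one of the phases exceeds $c_0$ is negligible. In the remaining region the two phases can be used as variables. The function $T^2|\Theta|^2$ is an approximate identity of scale $1/T$, and its mass is $2\pi^2$ by Plancherel's theorem. With $q=j_1+j_2$, the first term therefore tends to
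\[
16\pi^2\iint\chi(q,j_3)^2\chi(j_1,j_2)^2\,\delta(\Omega(q,j_3))\,\delta(\Omega(j_1,j_2))\prod_in_0(j_i)\,\dd j_1\dd j_2 .
\]
By \eqref{WK}, this is $n_2^{\rm kin}(k)$.

\medskip\noindent\emph{Localization of the second term.}
By the Cauchy--Schwarz inequality, we may restrict the second term to the set where the four phases are at most $R/T$ in modulus. The error vanishes when $T\to\infty$ and then $R\to\infty$. On this set, each of the two trees gives a cyclic order of $j_1,j_2,j_3,-k$, by Lemma \ref{geo}(iii).

Up to $\mathcal O(R/T)$, the first order writes these four vectors as $k_{ac},k_{cd},k_{db},k_{ba}$. If the second order is different, two of the numbers $a,b,c,d$ coincide up to $\mathcal O(R/T)$. Since $a\ne b$, such configurations have measure $\mathcal O((R/T)^3)$, and they are negligible.

If the two orders agree, then $j_2$ is a neighbour of both $j_1$ and $j_3$. The order is $(j_1,j_2,j_3,-k)$ or its reverse. These two cases give complex conjugate contributions, so we treat the first. We use the variables
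\[
c=a(j_2),\qquad d=b(j_2),\qquad\lambda=T\big(b(j_1)-c\big),\qquad\mu=T\big(d-a(j_3)\big).
\]
Put $x_1=a-c$, $x_2=c-d$ and $x_3=d-b$. Because of the cut-offs, all the differences of $a,b,c,d$ are bounded away from zero. For bounded $(\lambda,\mu)$, the relation $\dd j=2\kappa|j_x|\,\dd a(j)\,\dd b(j)$ gives
\begin{equation}\label{jac}
T^2\,\dd j_1\dd j_2\longrightarrow4\kappa^2\,\frac{|x_1x_2x_3|}{|a-b|}\,\dd c\,\dd d\,\dd\lambda\,\dd\mu .
\end{equation}
The product of the four symbols tends to
\begin{equation}\label{symb}
(a-b)^2(a-d)(c-b)\,(\psi_{ab}\psi_{ac}\psi_{cd}\psi_{db})^2\,\psi_{ad}^2\psi_{cb}^2 .
\end{equation}
By \eqref{factor} and \eqref{faces},
\begin{align*}
-T\Omega(j_1,j_2)&\to12x_1x_2\lambda,&-T\Omega(j_1+j_2,j_3)&\to12x_3\big(x_1\lambda+(a-d)\mu\big),\\
-T\Omega(j_2,j_3)&\to12x_2x_3\mu,&-T\Omega(j_1,j_2+j_3)&\to12x_1\big((c-b)\lambda+x_3\mu\big).
\end{align*}

\medskip\noindent\emph{The overlap of the two routes.}
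Let $s'<s$ be the times in the first tree, and $t'<t$ those in the second. In the limit, both factors $\Theta$ are integrals of $e^{12i(x_1\lambda X+x_3\mu Y)}$, with
\[
(X,Y)=\big(x_2s'+x_3s,\ (a-d)s\big)\qquad\text{and}\qquad(X,Y)=\big((c-b)t,\ x_1t+x_2t'\big)
\]
respectively. These maps send the time domains to two triangles $\Delta$ and $\Delta'$. Their Jacobians are $|x_2(a-d)|$ and $|x_2(c-b)|$. By Plancherel's theorem, the integral over $(\lambda,\mu)\in\R^2$ of the first factor times the conjugate of the second equals
\begin{equation}\label{overlap}
\frac{\pi^2}{36\,|x_1x_2x_3|}\cdot\frac{|\Delta\cap\Delta'|}{|x_2(a-d)(c-b)|}.
\end{equation}

To compute the area, set $X=(c-b)(\theta_0+\theta_1d)$ and $Y=(a-d)(\theta_0+\theta_1c)$. The Jacobian is $|x_2(a-d)(c-b)|$, and one checks that
\[
s=\theta_0+\theta_1c,\qquad s'=\theta_0+\theta_1b,\qquad t=\theta_0+\theta_1d,\qquad t'=\theta_0+\theta_1a .
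\]
The conditions $s'<s$ and $t'<t$ are compatible exactly when $(a-d)(b-c)>0$, and they then fix the sign of $\theta_1$. Let $\ell=\operatorname{diam}\{a,b,c,d\}$. For $|\theta_1|\le1/\ell$, the four times lie in $[0,1]$ when $\theta_0$ belongs to an interval of length $1-\ell|\theta_1|$. For larger $|\theta_1|$ they never do. So the second fraction in \eqref{overlap} equals $1/(2\ell)$ if $(a-d)(b-c)>0$, and $0$ otherwise.

We multiply \eqref{jac}, \eqref{symb} and \eqref{overlap} by the factor $16$ of \eqref{G33}, and by $2$ for the two orders. The numerical constant is $32\cdot4\kappa^2\cdot\pi^2/72=\gamma^2$. The second term of \eqref{G33} thus tends to
\[
-\frac{\gamma^2}{2}|a-b|\iint W^{\rm int}\,(\psi_{ab}\psi_{ac}\psi_{cd}\psi_{db})^2\,n_0(k_{ac})n_0(k_{cd})n_0(k_{db})\,\dd c\,\dd d .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The assumption on $(a,b,c,d)$ is open. After a small perturbation, $x_1+x_2+x_3$ differs from all the numbers $\pm x_i$ and $\pm x_i\pm x_j$. Choose $n^*$ satisfying Hypothesis \ref{hyp}, positive at $k_{ac},k_{cd},k_{db}$, and supported very close to these points and their opposites. Then a neighbourhood of $k_{ab}$ avoids $\mathcal S\cup(\mathcal S+\mathcal S)$, where $\mathcal S$ is the support of $n^*$.

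Let $\mathcal R(n_0)=n_2^{\rm kin}-n_2$. By Theorem \ref{th2}, $\mathcal R(n^*)>0$ almost everywhere near $k_{ab}$. So $\int f\,\mathcal R(n^*)>0$ for some $f\in\mathcal G$.

By \eqref{nr}, $\int f\,\mathcal R(n_0)$ is a pointwise limit of cubic forms in $n_0$. Hence $c_\theta=-\int f\,\mathcal R(\bar n+\theta n^*)$ is a polynomial in $\theta\ge0$ of degree three, with leading coefficient $-\int f\,\mathcal R(n^*)\neq0$. It has at most three zeros. The expansion in $\tau$ follows from Theorem \ref{th1}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ACG} I. Ampatzoglou, C. Collot, P. Germain, \emph{Derivation of the kinetic wave equation for quadratic dispersive problems in the inhomogeneous setting}, Amer. J. Math. 147 (2025).
\bibitem{AGV} V. I. Arnold, S. M. Gusein-Zade, A. N. Varchenko, \emph{Singularities of differentiable maps}, Vol. II, Birkh\"auser, 1988.
\bibitem{BBvH} A. Bandeira, M. Boedihardjo, R. van Handel, \emph{Matrix concentration inequalities and free probability}, Invent. Math. 234 (2023).
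\bibitem{Davie} A. M. Davie, \emph{Differential equations driven by rough paths: an approach via discrete approximation}, Appl. Math. Res. Express (2007).
\bibitem{DH1} Y. Deng, Z. Hani, \emph{Full derivation of the wave kinetic equation}, Invent. Math. 233 (2023).
\bibitem{DH2} Y. Deng, Z. Hani, \emph{Long time justification of wave turbulence theory}, arXiv:2311.10082.
\bibitem{DNY} Y. Deng, A. Nahmod, H. Yue, \emph{Random tensors, propagation of randomness, and nonlinear dispersive equations}, Invent. Math. 228 (2022).
\bibitem{dSST} A.-S. de Suzzoni, A. Stingo, A. Touati, \emph{Wave turbulence for a semilinear Klein--Gordon system}, preprint, 2025.
\bibitem{dST} A.-S. de Suzzoni, N. Tzvetkov, \emph{On the propagation of weakly nonlinear random dispersive waves}, arXiv:1208.5613.
\bibitem{Faou} E. Faou, \emph{Linearized wave turbulence convergence results for three-wave systems}, arXiv:1805.11269.
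\bibitem{Gub} M. Gubinelli, \emph{Rough solutions for the periodic Korteweg--de Vries equation}, Commun. Pure Appl. Anal. 11 (2012).
\bibitem{Her} F. Hern\'andez, \emph{Lecture notes on quantum diffusion and random matrix theory}, arXiv:2511.04380.
\bibitem{KKNN} K. V. Kolluru, G. Krstulovic, A. C. Newell, S. Nazarenko, \emph{Wave kinetics and thermalization in Kadomtsev--Petviashvili-I system}, arXiv:2607.06119.
\bibitem{Luk} J. Lukkarinen, \emph{Asymptotics of resolvent integrals: the suppression of crossings for analytic lattice dispersion relations}, J. Math. Pures Appl. 87 (2007).
\bibitem{LS} J. Lukkarinen, H. Spohn, \emph{Weakly nonlinear Schr\"odinger equation with random initial data}, Invent. Math. 183 (2011).
\bibitem{Naz} S. Nazarenko, \emph{Wave turbulence}, Lecture Notes in Physics 825, Springer, 2011.
\bibitem{Pis} G. Pisier, \emph{Probabilistic methods in the geometry of Banach spaces}, in Lecture Notes in Math. 1206, Springer, 1986.
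\bibitem{ST} G. Staffilani, M.-B. Tran, \emph{On the wave turbulence theory for a stochastic KdV type equation}, arXiv:2106.09819.
\bibitem{Zak} V. E. Zakharov, \emph{Turbulence in integrable systems}, Stud. Appl. Math. 122 (2009).
\bibitem{ZS} V. E. Zakharov, E. I. Schulman, \emph{Degenerative dispersion laws, motion invariants and kinetic equations}, Physica D 1 (1980), 192--202.
\end{thebibliography}

\end{document}
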